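\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\PP}{\mathcal P}
\newcommand{\LL}{\mathcal L}
\newcommand{\Sing}{\mathfrak S}
\newcommand{\x}{\mathbf x}
\newcommand{\bt}{\mathbf t}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\sumr}{\sideset{}{^*}\sum_{r\bmod q}}

\title{The integral Hasse principle for almost all Fermat near misses}
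\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the integral Hasse principle holds for $100\%$ of the affine surfaces $x^4+y^4-w^2=n$, as $n$ runs through the integers. In particular, the integers of this form have natural density $5/8$. The Hasse principle also holds for almost all $n$ for every indefinite form $ax^4+by^4+cw^2$, with solutions in a prescribed residue class and of nearly minimal size. These results are unconditional. They are the weighted quartic analogue of the conjecture that almost all admissible integers are sums of three cubes.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A conjecture of Heath-Brown \cite{HB92} predicts that every integer $n\not\equiv\pm4\pmod 9$ is a sum of three cubes. Even the statement for almost all such $n$ is known only conditionally. Diaconu \cite{Di} deduced it from a conjectural count of the zeros of a sum of six cubes, and Wang \cite{Wa} from hypotheses which include the Ratios Conjectures for Hasse--Weil $L$-functions. For the Markoff surfaces, which are fibred in conics, the corresponding statement is a theorem of Ghosh and Sarnak \cite{GS}.

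We consider the weighted quartic analogue
\begin{equation}\label{eq:main}
x^4+y^4-w^2=n,
\end{equation}
whose solutions Alessandr\`i and Loughran \cite{AL} call \emph{Fermat near misses}. As for three cubes, the surface is the complement of a smooth anticanonical curve in a del Pezzo surface, and for general $n$ it has no conic bundle over $\Q$. For several special shapes of $n$, it is shown in \cite{AL} that one suitable solution leads to a non-thin set of solutions. The existence of a first solution is left open there. Alessandr\`i and He \cite{AH} determined when there is an integral Brauer--Manin obstruction for $n=m^2$, with $m$ odd and squarefree. Their criterion gives infinitely many failures of the integral Hasse principle, and shows that $100\%$ of these $m$ are unobstructed. It does not produce integral points.

Our main theorem produces integral points for almost all $n$.

\begin{theorem}\label{thm:A}
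Equation \eqref{eq:main} is soluble in $\Z_p$ for all primes $p$ if and only if
\[
n\not\equiv3,4,5,6,10,11\pmod{16}.
\]
Among these $n$, only $o(N)$ with $|n|\le N$ fail to have a solution in integers. Hence the integers of the form $x^4+y^4-w^2$ have natural density $5/8$.
\end{theorem}

We prove a more general statement. Let
\[
G(x,y,w)=ax^4+by^4+cw^2,
\]
where $a,b,c$ are non-zero integers, not all of the same sign. Fix integers $M\ge1$ and $x_0,y_0,w_0$. Call $n$ \emph{admissible} if the system
\begin{equation}\label{eq:system}
G(x,y,w)=n,\qquad (x,y,w)\equiv(x_0,y_0,w_0)\pmod M
\end{equation}
is soluble in $\Z_p$ for every $p$. The admissible integers have positive lower density (Remark~\ref{rem:positive}).

\begin{theorem}\label{thm:B}
Let $K\ge1$, and let $\Lambda$ be any function tending to infinity. For all admissible $n$ outside a set of density zero, the system \eqref{eq:system} has at least $K$ solutions in positive integers with
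\[
\max(x,y)\le |n|^{1/4}\Lambda(|n|).
\]
\end{theorem}

The size of the solutions is nearly optimal: those with $\max(x,y)\le\eps|n|^{1/4}$ account for a set of $n$ of upper density $O(\eps^2)$.

The proof is a variance argument, as in \cite{GS,Di,Wa}. It needs a bound for the non-diagonal solutions of $G(x_1,y_1,w_1)=G(x_2,y_2,w_2)$ which matches the Hardy--Littlewood prediction, including its constant. For cubes this is the conjectural step. Here the equation reads
\begin{equation}\label{eq:F}
F(\x):=ax_1^4+by_1^4-ax_2^4-by_2^4=cuv,\qquad u=w_2-w_1,\quad v=w_1+w_2,
\end{equation}
with $x_i,y_i\asymp P$ and $v\asymp P^2$. The closest earlier results are those of Robert \cite{Ro} and of La Bret\`eche and Tenenbaum \cite{BT} on sums of powers. They bound the number of $v$ by the Erd\H os--Hooley $\Delta$-function and lose an unbounded factor, which in \cite{BT} is a power of $\log\log P$.

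Theorem~\ref{thm:moment} below has no loss, once $x$ and $y$ are restricted to a set of positive density. Its proof has three parts.
\begin{enumerate}
\item We count the solutions of $v\mid F(\x)$ on average over $v\le P^2(\log P)^{-1000}$.
\item Near $P^2$, we show that the moduli with too few prime factors are negligible. Thus $F(\x)=cuv$ may be assumed to have nearly twice the normal number of prime factors.
\item The divisors of such an integer are usually very evenly spread. So the count hardly changes when $v$ is moved from $P^2$ into the range of (1).
\end{enumerate}

Several techniques come from earlier work. Shortening a Weyl sum at rational points by removing a factor of the variable follows Br\"udern and Wooley \cite{BW}. Sorting characters by the size of a short sum over primes follows Matom\"aki and Radziwi\l\l\ \cite{MR}. Lemma~\ref{lem:UI} is a form of the efficient differencing of Vaughan \cite{Va89} and Wooley \cite{Wo}. It is close to the argument with marked primes of Chow and Dietmann, as presented and developed by Davidson \cite{Da}. High moments of the distribution of divisors go back to Maier and Tenenbaum \cite{MT}.

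\subsection{Structure of the paper}
Section~\ref{sec:prelim} collects known results and defines the set in which $x$ and $y$ lie. Section~\ref{sec:div} treats divisors and supplies part (3). Section~\ref{sec:mod} supplies parts (1) and (2). Section~\ref{sec:local} deals with local solubility. We bound the second moment in Section~\ref{sec:moment} and deduce the two theorems in Section~\ref{sec:density}.

\begin{notation}
The parameter $P$ is large, and
\[
\LL=\log P,\qquad L=\log\log P,\qquad z=P^{1/L^2},\qquad R=\LL^{1/10^{10}}.
\]
We write $e(\alpha)=e^{2\pi\ii\alpha}$, and $q\sim Q$ for $Q<q\le2Q$. A star restricts a sum to reduced residues. We write $\tau(n)$ for the number of positive divisors of $n\ne0$, and $\omega(n;\mathcal S)$ for the number of primes of $\mathcal S$ dividing $n$. Integrals over $\widehat\Z=\prod_p\Z_p$ use the Haar probability measure. Implied constants may depend on $a,b,c,M$, on an arbitrarily small $\eps>0$, and on functions and intervals described as fixed.
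\end{notation}

\section{Preliminaries}\label{sec:prelim}

\subsection{Known results}
We use the upper bound sieve and the fundamental lemma \cite[Ch.~6]{IK}, and the following statements.

\begin{itemize}
\item[(K1)] A smooth quartic surface over $\Q$ has $O(X^{16/9+\eps})$ rational points of height at most $X$ outside its lines \cite{HB02}. On each of the $48$ lines of a diagonal quartic surface, the four terms cancel in pairs. So a non-singular diagonal quartic form has $O(X^{9/5})$ integer zeros in $[1,X]^4$ whose terms do not cancel in pairs. In particular $F_0=x_1^4+y_1^4-x_2^4-y_2^4$ has $O(X^2)$ zeros there.

\item[(K2)] Let $\Delta(n)=\max_Y\#\{d\mid n:Y<d\le eY\}$. Then $\sum_{n\le X}\Delta(n)\ll X(\log X)^\eps$ for $X\ge2$; see \cite{HT,KT}.

\item[(K3)] If $f$ is multiplicative and $0\le f\le1$, then $\sum_{n\le X}f(n)\ll X\exp\sum_{p\le X}(f(p)-1)/p$; see \cite[Theorem~01]{HT}.

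\item[(K4)] For $(r,q)=1$, the sum $\sum_{x\bmod q}e(rx^4/q)$ is $O(q^{3/4})$, and it is $O(q^{1/2})$ for prime $q$. If $f\in\Z[x]$ is quartic and its non-constant coefficients have no common factor with $q$, then $\sum_{x\bmod q}e(f(x)/q)\ll q^{3/4+\eps}$. See \cite[Chs.~4 and~7]{Va}.

\item[(K5)] The large sieve \cite[Ch.~7]{IK}: summing over primitive characters of conductor at most $T$,
\[
\sum_\chi\Big|\sum_{n\le X}\gamma_n\chi(n)\Big|^2\le(T^2+X)\sum_{n\le X}|\gamma_n|^2 .
\]

\item[(K6)] If $t_1,\dots,t_{16}$ are real and all $|t_i|>2\eta$, then at most $\binom{16}{8}<2^{16}/5$ of their subset sums lie in $[-\eta,\eta]$; see \cite{Er}.
\end{itemize}

\subsection{Marked integers}
For $1\le i\le10^{13}$, let $\PP_i$ be the set of primes $p\equiv1\pmod M$ in $(R^i,R^{i+1}]$. We call these primes \emph{marked}. Let $\A=\A(x_0)$ be the set of $x\equiv x_0\pmod M$ with exactly one prime factor, counted with multiplicity, in each $\PP_i$. Define $\A_i$ in the same way, except that $x$ has no prime factor in $\PP_i$. Then
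\begin{equation}\label{eq:split}
\A=\bigsqcup_{p\in\PP_i}p\A_i .
\end{equation}
These definitions also make sense in $\widehat\Z$. By Mertens' theorem for progressions, as $P\to\infty$,
\[
\theta_P:=\prod_i\Big(\sum_{p\in\PP_i}\frac1p\Big)\prod_{p\in\PP_i}\Big(1-\frac1p\Big)\longrightarrow\theta>0,
\]
where $\theta$ depends only on $M$.

\begin{lemma}\label{lem:marked}
Let $q\le\LL^{1000}$ and $X\ll P$. If $f$ has period $q$ and $|f|\le1$, then for every fixed $A$
\[
\sum_{x\in\A,\ 1\le x\le X}f(x)=X\int_\A f+O(P\LL^{-A}).
\]
If $q$ has no marked prime factor, then $\int_\A f=\theta_P\int_{x_0+M\widehat\Z}f$. In all cases $\int_\A e(rx^4/q)\,dx\ll q^{-1/5}+R^{-1/2}$ for $(r,q)=1$.
\end{lemma}

\begin{proof}
Write $x=dx'$, where $d$ is the product of the marked primes of $x$. There are $\LL^{O(1)}$ choices for $d$ and for $x'$ modulo $qM$. For each choice, sieve $x'$ by the marked primes, which are at most $\LL^{1001}$. The fundamental lemma with level $P^{1/2}$ gives the expected main term with error $O(P\exp(-\LL^{1/2}))$. This proves the first claim. The second is the Chinese remainder theorem.

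If $q$ has no marked prime factor, the last claim follows from (K4). Otherwise let $p^j\,\|\,q$ with $p$ marked and $j\ge1$, and integrate over $\Z_p$ first. The non-units contribute $O(1/p)$. On the units the indicator of $\A$ is constant, and the exponential has integral $O(p^{-1/2})$ if $j=1$ and zero if $j\ge2$.
\end{proof}

\subsection{A binary congruence}
Let $q_2$ be the squarefull part of $q$, and put $\kappa(q)=q_2^{1/2}/q$. Thus $q^{-1}\le\kappa(q)\le q^{-1/2}$. For $Q\ge1$,
\begin{equation}\label{eq:kappa}
\sum_{q\sim Q}\kappa(q)\ll\sum_{q_2\le2Q\text{ squarefull}}q_2^{-1/2}\ll\log 2Q.
\end{equation}

\begin{lemma}\label{lem:binary}
The congruence $x_1^4\equiv x_2^4\pmod q$ has $O\big(\tau(q)^3(X+\kappa(q)X^2)\big)$ solutions in $[1,X]^2$.
\end{lemma}

\begin{proof}
Put $g=(x_1,x_2)$ and $q'=q/(q,g^4)$. The primitive vector $(x_1/g,x_2/g)$ lies in one of the $O(\tau(q)^2)$ lattices $x\equiv\zeta y\pmod{q'}$ with $\zeta^4\equiv1$. Each lattice has $O(1+X^2/(g^2q'))$ primitive vectors in $[1,X/g]^2$. Sum over $g\le X$ and use
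\[
\sum_{g\ge1}(q,g^4)g^{-2}\ll\tau(q)q_2^{1/2}.
\]
This holds because the Euler factor at $p^j\,\|\,q$ is at most $2$ if $j=1$, and at most $3p^{j/2}$ if $j\ge2$.
\end{proof}

\section{Divisors of values of quartic forms}\label{sec:div}

Put $\ell=(\log\log z)/1000$. Let $\B$ be the set of primes $p\le z$ not dividing $2abcM$. We divide it into the blocks
\[
\B_j=\{p\in\B:(j-1)\ell<\log\log p\le j\ell\},\qquad1\le j\le1000,
\]
so that $\sum_{p\in\B_j}1/p=\ell+O(1)$. The letter $m$ will denote a squarefree product of primes of $\B$. For $n\ne0$, let $m(n)$ be the product of the primes of $\B$ which divide $n$ exactly once.

Call $n\neq0$ \emph{tame} if $\omega(n;\B)\le L^2/100$ and $p^2\mid n$ for at most $\ell/100$ primes $p\in\B$. Then $m(n)\le P^{1/100}$.

\subsection{Sieve estimates}

\begin{lemma}\label{lem:sieve}
Let $H$ be $F$ or $F_0$, and let $P^{1/2}\le X\ll P$. Let the sums below run over $\x\in[1,X]^4$ with $H=H(\x)\ne0$.
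\begin{itemize}
\item[(a)] $\sum\tau(H)^2\ll X^4\LL^{C_0}$ for an absolute constant $C_0$.
\item[(b)] $\sum_{H\text{ not tame}}\tau(H)\ll X^4\LL^{-1}$.
\item[(c)] For every function $g\ge0$,
\[
\sum_{H\text{ tame}}\tau\big(H/m(H)\big)\,g\big(m(H)\big)\ll X^4\LL^{-1+\eps}\sum_{m\le P}\frac{g(m)}m .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $\varrho(d)$ be the density of the $\x$ with $d\mid H(\x)$. This is a multiplicative function. Orthogonality and (K4) give $\varrho(d)\ll\tau(d)/d$ and $\varrho(p)=1/p+O(p^{-2})$. For $d\le X$ there are $O(\varrho(d)X^4)$ such $\x$ in the box.

We use Landreau's inequality \cite{La} in the following form: every $n\ge1$ has a divisor $d\le n^{1/100}$ with
\begin{equation}\label{eq:landreau}
\tau(n)\le(2\tau(d))^{201}.
\end{equation}
Indeed, start from the prime factorisation, and merge two factors whenever both are at most $n^{1/200}$. This ends with at most $201$ factors, each prime or at most $n^{1/100}$. Part (a) follows.

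The number of $\x$ with $\omega(H;\B)\ge k=\lfloor L^2/100\rfloor$ is $\ll X^4(L+O(1))^k/k!$. The number with $H$ divisible by the squares of $k'=\lfloor\ell/100\rfloor$ primes of $\B$ is $\ll X^4O(1)^{k'}/k'!$. The moduli used here are at most $P^{1/100}$. Both bounds are $O(X^4\LL^{-A})$ for every $A$, so (b) follows from (a) and Cauchy's inequality.

For (c), fix $m=m(H)$ and apply \eqref{eq:landreau} to $|H|/m$. Multiply the resulting $d$ by each prime of $\B$ dividing it exactly once, and call the result $d'$. Then $md'\mid H$, $(m,d')=1$ and $md'\ll X^{1/10}$. No prime of $\B$ divides $d'$ exactly once.

For each $p\in\B$ with $p\nmid md'$, the vector $\x$ avoids the classes modulo $p^2$ on which $p\,\|\,H$. These classes have density $1/p+O(p^{-2})$, which is less than $1$. Apply the upper bound sieve in each class modulo $md'$. For given $m$ and $d'$, the number of $\x$ is
\[
\ll X^4\varrho(md')\frac{md'}{\varphi(md')\log z}\ll X^4\LL^{-1+\eps}\frac{\tau(d')}{md'}.
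\]
Finally, $\sum_{d'}\tau(d')^{202}/d'\ll(\LL/\log z)^{O(1)}\ll\LL^\eps$.
\end{proof}

For a function $\phi$ on $\R/\Z$, put
\[
E_\phi(q)=\frac1q\sumr|\phi(r/q)|^4 .
\]

\begin{corollary}\label{cor:crude}
Let $P^{1/2}\le X\ll P$ and $\phi(\alpha)=X^{-1}\sum_{1\le x\le X}\gamma_xe(\alpha x^4)$, with $\gamma_x\ll1$. For all $Q>0$,
\[
\sum_{q\sim Q}E_\phi(q)\ll\LL^\eps+QX^{-2}.
\]
\end{corollary}

\begin{proof}
Completing the sum over $r$ gives $E_\phi(q)\ll X^{-4}\#\{\x\in[1,X]^4:q\mid F_0(\x)\}$. The zeros of $F_0$ contribute $O(QX^{-2})$ by (K1). A non-zero value $n$ has at most $\tau(n/m)\Delta(m)\le\tau(n)$ divisors $q\sim Q$, where $m=m(n)$. Now use Lemma~\ref{lem:sieve}(b),(c) and (K2).
\end{proof}

\subsection{Moving a divisor}
Call $m$ \emph{rich} if $\omega(m;\B_j)\ge1.95\ell$ for every $j$. In the next result, what matters is that the exponent of $\LL$ is less than $1$.

\begin{proposition}\label{prop:move}
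Let $h$ be smooth and supported in a fixed compact interval. Let $\chi$ be a character modulo $2M$, and let $\lambda\ge1$. Put $h^\flat(\xi)=h(\xi)-h(\xi+\lambda)$ and
\[
g(m)=\sup_{\xi\in\R}\Big|\sum_{d\mid m}\chi(d)h^\flat(\xi+\log d)\Big|.
\]
There is a constant $A$, independent of $h$, $\lambda$ and $P$, such that
\[
\sum_{m\text{ rich}}\frac{g(m)}m\ll\lambda\|h\|_{C^A}\LL^{1-1/1000}.
\]
\end{proposition}

\begin{proof}
Assume $\|h\|_{C^A}\le1$, with $A$ large. We will prove
\begin{equation}\label{eq:sixteen}
\sum_{m\text{ rich}}\frac{g(m)^{16}}{m\,\tau(m)^{15}}\ll\lambda^{16}(\log z)^{2-16.03}.
\end{equation}
This suffices, by H\"older's inequality and the bound $\sum_m\tau(m)/m\ll(\log z)^2$, since $2-16.03/16<0.999$.

Let $D(\xi)$ be the sum defining $g(m)$. Then $g(m)^{16}\ll\int|D|^{16}+\int|D'|^{16}$. As $D'$ is the same sum formed with $h'$, it is enough to treat $\int|D|^{16}$.

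\smallskip
\emph{Passing to sums over primes.} Write $h^\flat(\xi)=\int\beta(t)e^{\ii t\xi}\,dt$, so that
\[
\beta(t)\ll\lambda\min(1,|t|)(1+|t|)^{1-A},\qquad D(\xi)=\int\beta(t)e^{\ii t\xi}\prod_{p\mid m}\big(1+\chi(p)p^{\ii t}\big)\,dt.
\]
For $i\le8$ put $\beta_i=\beta$ and $\chi_i=\chi$. For $8<i\le16$ put $\beta_i(t)=\overline{\beta(-t)}$ and $\chi_i=\bar\chi$. For $S\subseteq\{1,\dots,16\}$ let $t_S=\sum_{i\in S}t_i$ and $\chi_S=\prod_{i\in S}\chi_i$. Let $\Pi$ be the hyperplane $t_1+\dots+t_{16}=0$. Then
\[
\int|D|^{16}=2\pi\int_\Pi\prod_i\beta_i(t_i)\prod_{p\mid m}\Big(\sum_S\chi_S(p)p^{\ii t_S}\Big)\,d\bt .
\]
The same identity holds when the primes of $m$ are replaced by any finite list of primes, with repetitions allowed. So the right side is non-negative for every list. An $m$ with $k_j$ primes in $\B_j$ comes from $\prod_jk_j!$ lists arranged by blocks. Summing over all such lists gives
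\begin{equation}\label{eq:lists}
\sum_{m\text{ rich}}\frac{\int|D|^{16}}{m\,\tau(m)^{15}}\le2\pi\int_\Pi\prod_i|\beta_i(t_i)|\prod_{j=1}^{1000}\ \sum_{k\ge1.95\ell}\frac{|Z_j(\bt)|^k}{2^{15k}k!}\,d\bt,
\end{equation}
where $Z_j(\bt)=\sum_S\sum_{p\in\B_j}\chi_S(p)p^{-1+\ii t_S}$.

Put
\[
\eta_j=e^{-(j-1)\ell},\qquad\mathcal S_j=\{S:|t_S|\le\eta_j\},\qquad\vartheta_j=2^{-16}\#\mathcal S_j\in[2^{-15},1].
\]
If $S\notin\mathcal S_j$, then $|t_S|\log p>1$ throughout $\B_j$, and the sum over $p$ is $O(\log(2+|\bt|))$. To see this, bound the primes with $\log p\le2+|\bt|$ trivially. For the others, use partial summation and the prime number theorem modulo $2M$. Thus $|Z_j|\le2^{16}\vartheta_j\big(\ell+O(\log(2+|\bt|))\big)$, and the product over $j$ in \eqref{eq:lists} is
\[
\ll(2+|\bt|)^{O(1)}(\log z)^2\prod_j\vartheta_j^{1.95\ell}.
\]
The decay of $\beta$ absorbs the power of $2+|\bt|$. It remains to show, uniformly for unit cubes $\mathcal C$ in $\Pi$, that
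\begin{equation}\label{eq:cube}
\int_{\mathcal C}\prod_i\min(1,|t_i|)\prod_j\vartheta_j^{1.95\ell}\,d\bt\ll(\log z)^{-16.03}.
\end{equation}

\smallskip
\emph{The integral over a cube.} Let $r_j\le15$ be the rank, on $\Pi$, of the linear forms $t_S$ with $S\in\mathcal S_j$. Let $n_j$ be the number of $i$ with $|t_i|\le C_1\eta_j$. Here $C_1\ge2$ is an absolute constant, so large that $r_j=15$ implies $n_j=16$.

Divide $\mathcal C$ into $O(1)$ cells on which all $\mathcal S_j$ and $n_j$ are constant. The families $\mathcal S_j$ decrease with $j$. Choosing nested bases among the forms $t_S$, we see that a cell has volume $\ll\prod_{j\ge2}e^{-r_j\ell}$. On the cell, $\prod_i\min(1,|t_i|)\ll\prod_{j\ge2}e^{-n_j\ell}$. We claim that
\begin{equation}\label{eq:block}
1.95\log\vartheta_j+(16-r_j)-n_j\le-0.05 .
\end{equation}
This bounds the integral by $O(e^{-16.05\cdot999\ell})$, which proves \eqref{eq:cube}.

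The indicator vectors of the sets in $\mathcal S_j$ span a space of dimension $r_j+1$. Such a space contains at most $2^{r_j+1}$ vectors with entries $0$ and $1$. So $\vartheta_j\le2^{r_j-15}$. As $1.95\log2>1.35$, the left side of \eqref{eq:block} is at most
\[
1-0.35(15-r_j)-n_j .
\]
This settles the case $r_j\le12$, the case $r_j=15$, and the case $r_j\in\{13,14\}$ with $n_j\ge1$. In the remaining case $r_j\ge13$ and $n_j=0$. Then (K6) gives $\vartheta_j<1/5$, and the left side is at most $3-1.95\log5<-0.1$.
\end{proof}

\section{Fourth powers to large moduli}\label{sec:mod}

Let $\psi$ be smooth and supported in a fixed interval $[1/C,C]$, with $\|\psi\|_{C^2}\le1$. In this section
\begin{equation}\label{eq:phi}
\phi(\alpha)=\frac1P\sum_{x\in\A}\psi(x/P)e(\alpha x^4).
\end{equation}
For each index $i$, the decomposition \eqref{eq:split} gives
\[
\phi(\alpha)=\sum_{p\in\PP_i}\frac1p\phi_p(p^4\alpha),\qquad\phi_p(\alpha)=\frac pP\sum_{x\in\A_i}\psi(px/P)e(\alpha x^4).
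\]
We first remove the primes which divide the modulus.

\begin{lemma}\label{lem:extract}
Let $\mathcal Q\subseteq(Q,2Q]$. Suppose that $\sum_{p\in\PP_i,\,p\mid q}1/p\le\delta$ for all $q\in\mathcal Q$. Then
\[
\sum_{q\in\mathcal Q}E_\phi(q)\ll\sum_{q\in\mathcal Q}\frac1q\sumr\Big|\sum_{p\in\PP_i,\ p\nmid q}\frac1p\phi_p\Big(\frac{p^4r}q\Big)\Big|^4+\delta^3\Big(\LL^\eps+\frac{QR^{i+1}}{P^2}\Big).
\]
\end{lemma}

\begin{proof}
By H\"older's inequality, the fourth power of the sum over $p\mid q$ is at most $\delta^3\sum_{p\mid q}p^{-1}|\phi_p(p^4r/q)|^4$. Put $q'=q/(q,p^4)=q/p^j$, where $1\le j\le4$. The map $r\mapsto p^4r/q$ takes each reduced fraction of denominator $q'$ at most $q/q'$ times. Hence
\[
\frac1q\sumr|\phi_p(p^4r/q)|^4\le E_{\phi_p}(q').
\]
By Corollary~\ref{cor:crude}, the sum over $q'\sim Q/p^j$ is $O(\LL^\eps+Qp/P^2)$. Finally, $\sum_{p\in\PP_i}1/p\ll1$.
\end{proof}

\subsection{Moduli below \texorpdfstring{$P^2$}{P2}}

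\begin{proposition}\label{prop:level}
For $1\le Q_0\le R$ we have
\[
\sum_{Q_0<q\le P^2\LL^{-1000}}E_\phi(q)\ll Q_0^{-1/4}.
\]
\end{proposition}

\begin{proof}
Suppose first that $q\le\LL^{1000}$. Bound two factors $|\phi|$ by Lemma~\ref{lem:marked} and partial summation. Bound the mean of the other two by Lemma~\ref{lem:binary}. This gives
\[
E_\phi(q)\ll(q^{-2/5}+R^{-1})\tau(q)^3\kappa(q).
\]
By \eqref{eq:kappa}, these $q$ contribute $O(Q_0^{-1/4}+R^{-1}\LL^\eps)$.

It now suffices to prove $\sum_{q\sim Q}E_\phi(q)\ll\LL^{-3}$ for $\LL^{1000}\le Q\le P^2\LL^{-1000}$. Apply Lemma~\ref{lem:extract} with $R^i=\LL^{120}$. Then $\delta\ll\LL^{-119}$, so its last term is negligible. Divide $\PP_i$ into $O(L)$ sets $\PP'=\PP_i\cap(U,2U]$, where $\LL^{120}\le U\le\LL^{121}$. Put $X=CP/U$, and separate $p$ from $x$ in $\psi(px/P)$ by Mellin inversion. After Cauchy's inequality in $p$, it is enough to show that
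\begin{equation}\label{eq:J}
\sum_{q\sim Q}J(q)\ll\LL^{-4+\eps},\qquad J(q)=\frac1q\sumr\Big(\frac1U\sum_{p\in\PP',\ p\nmid q}|f(p^4r/q)|^2\Big)^2 .
\end{equation}
Here $f(\alpha)=X^{-1}\sum_{1\le x\le X}\gamma_xe(\alpha x^4)$, with arbitrary coefficients $|\gamma_x|\le1$ independent of $p$ and $q$.

Call a primitive character $\chi$ \emph{large} if $|\sum_{p\in\PP'}\chi(p)|\ge\frac12U^{59/60}$. We include the trivial character among the primitive ones. For $1\le T\le2P^2$, let $j\ge1$ be least with $U^j\ge T^2$. Then $8j\le U^{1/60}$. Apply (K5) to the $j$th power of the sum over $\PP'$. The number of large characters of conductor at most $T$ is at most
\begin{equation}\label{eq:large}
\frac{2(2U)^j\,j!\,U^j}{(\frac12U^{59/60})^{2j}}\le2(8jU^{1/30})^j\le2U^{j/20}\ll UT^{1/10}.
\end{equation}

Let $N(q)$ be the number of characters $\chi$ modulo $q$ for which $\chi^4$ is induced by a large character. Each large character accounts for $O(\tau(q)^2)$ of them. For every other $\chi$ we have $|\sum_{p\in\PP'}\chi(p)^4|\le U^{59/60}$, because $q$ has $O(\LL)$ prime factors. By Parseval's identity on $(\Z/q\Z)^\times$,
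\[
J(q)=\frac1{q\varphi(q)}\sum_{\chi\bmod q}\Big|\frac1U\sum_{p\in\PP'}\chi(p)^4\Big|^2\,\Big|\sumr\bar\chi(r)|f(r/q)|^2\Big|^2 .
\]
Use Lemma~\ref{lem:binary} for the $N(q)$ exceptional characters, and Parseval's identity for the others. We get
\[
J(q)\ll U^{-1/30}E_f(q)+N(q)\tau(q)^7\big(X^{-2}+\kappa(q)^2\big).
\]

The first term sums to $O(\LL^{-4+\eps})$, by Corollary~\ref{cor:crude}. For the second, write $d_\chi$ for the conductor of $\chi$. By \eqref{eq:large},
\[
\sum_{q\sim Q}N(q)\tau(q)^7\ll\sum_{\chi\text{ large}}\ \sum_{q\le2Q,\ d_\chi\mid q}\tau(q)^9\ll QU\LL^{511}.
\]
After multiplication by $X^{-2}$ this is $O(\LL^{874}Q/P^2)$. Also $N(q)\ll UQ^{1/10+\eps}$, so \eqref{eq:kappa} gives
\[
\sum_{q\sim Q}N(q)\tau(q)^7\kappa(q)^2\ll UQ^{-1/4}.
\]
Both contributions are $O(\LL^{-100})$, which proves \eqref{eq:J}.
\end{proof}

\subsection{Sparse sets of moduli near \texorpdfstring{$P^2$}{P2}}
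We next show that the fourth moment of a marked Weyl sum cannot concentrate on a small set.

\begin{lemma}\label{lem:UI}
Let $P^{1/2}\le X\le P$ and $f(\alpha)=\sum_{x\in\A_i}\psi(x/X)e(\alpha x^4)$. Suppose that $0\le W\ll1$ and $\int_0^1W\ll R^{-100}$. Then
\[
\int_0^1|f|^4W\ll X^2R^{-5}.
\]
\end{lemma}

\begin{proof}
Choose $i'\in\{10,11\}$ with $i'\ne i$. For $p\in\PP_{i'}$, let $f_p$ be the part of $f$ with $p\mid x$, and put $f^*=f-f_p$. Then $f=\sum_pf_p$ and $R^{10}<p\le R^{12}$. By (K1),
\[
\|f\|_4,\ \|f^*\|_4\ll X^{1/2},\qquad\|f_p\|_4\ll(X/p)^{1/2}.
\]
We claim that
\begin{equation}\label{eq:mixed}
\int|f^*|^2|f_p|^2W\ll X^2p^{-3}.
\end{equation}
By Cauchy's inequality, the set where $|f_p|^2\le pX$ contributes $O(pX^2R^{-50})$. This is acceptable, since $p^4\le R^{48}$.

Let $g$ equal $|f_p|^2$ on the complementary set, and zero elsewhere. Then
\[
\int g\le\frac{\|f_p\|_4^4}{pX}\ll Xp^{-3},\qquad\|g\|_2\ll X/p .
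\]
Write $|f^*(\alpha)|^2=\sum_n\rho(n)e(n\alpha)$. Since $g$ has period $p^{-4}$, only the $n$ divisible by $p^4$ contribute to $\int|f^*|^2g$. We have $\rho(0)\ll X$ and
\[
\sum_{n\ne0,\ p^4\mid n}|\rho(n)|^2\ll X^2p^{-4}+X^{9/5}\ll X^2p^{-4}.
\]
Indeed, by (K1), all but $O(X^{9/5})$ solutions of $x_1^4-x_2^4=x_3^4-x_4^4\ne0$ have $(x_1,x_2)=(x_3,x_4)$. Moreover, for $p\nmid x_1$, the congruence $x_1^4\equiv x_2^4$ confines $x_2$ to at most four classes modulo $p^4$. Hence
\[
\int|f^*|^2g\ll X\cdot Xp^{-3}+Xp^{-2}\cdot Xp^{-1},
\]
which proves \eqref{eq:mixed}. It follows that
\[
\int|f|^3|f_p|W\ll\int|f||f_p|^3+\|ff^*\|_2\Big(\int|f^*|^2|f_p|^2W\Big)^{1/2}\ll X^2p^{-3/2}.
\]
Summing over $p\in\PP_{i'}$ proves the lemma.
\end{proof}

\begin{proposition}\label{prop:sparse}
Let $P^2\LL^{-1000}\le Q\ll P^2$. Let $\mathcal Q\subseteq(Q,2Q]$ have $O(QR^{-100})$ elements, each with $\omega(q;\B)\le L^2$. Then $\sum_{q\in\mathcal Q}E_\phi(q)\ll R^{-1/2}$.
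\end{proposition}

\begin{proof}
Let $i\ge1$ be least with $R^i\ge PQ^{-1/2}$. Then $i\le10^{13}$ and $R^{i+1}\ll R^2PQ^{-1/2}$. The marked primes lie in $\B$, so Lemma~\ref{lem:extract} applies with $\delta=L^2/R$. Its last term is $O(R^{-1}\LL^\eps)$.

For $p\nmid q$, multiplication by $p^4$ permutes the reduced residues. By H\"older's inequality, it therefore suffices to prove $\sum_{q\in\mathcal Q}E_{\phi_p}(q)\ll R^{-1}$ for each $p\in\PP_i$.

Put $X=P/p$ and $f=X\phi_p$, so that $X^2\le Q\ll R^4X^2$. The frequencies of $f$ are $O(Q^2)$. Convolution with a smooth reproducing kernel gives
\[
|f(\alpha)|^4\ll Q^2\int_0^1|f(\xi)|^4(1+Q^2\|\xi-\alpha\|)^{-2}\,d\xi .
\]
Put
\[
W(\xi)=\sum_{q\in\mathcal Q}\sumr(1+Q^2\|\xi-r/q\|)^{-2}.
\]
The fractions are $(2Q)^{-2}$-spaced, so $W\ll1$. Also $\int W\ll\#\mathcal Q/Q\ll R^{-100}$. By Lemma~\ref{lem:UI},
\[
\sum_{q\in\mathcal Q}E_{\phi_p}(q)\ll QX^{-4}\int|f|^4W\ll QX^{-2}R^{-5}\ll R^{-1}.\qedhere
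\]
\end{proof}

Call a positive integer $v$ \emph{poor} if $\omega(v;\B)\le L^2$ and $\omega(v;\B_j)<0.99\ell$ for some $j$. Let $\mathcal X$ be the set of integer vectors $\x=(x_1,y_1,x_2,y_2)$ with $x_1,x_2\in\A(x_0)$ and $y_1,y_2\in\A(y_0)$.

\begin{corollary}\label{cor:poor}
Fix $A>1$. There are $o(P^4)$ pairs $(\x,v)$ with $\x\in\mathcal X\cap[P/A,AP]^4$ and $v$ poor, such that $v\mid F(\x)$ and $P^2\LL^{-A}\le v\le AP^2$.
\end{corollary}

\begin{proof}
Apply (K3) to $0.99^{\omega(v;\B_j)}$. For $Y\ge P$, the number of poor $v\le Y$ is
\begin{equation}\label{eq:poor}
\ll Y\,0.99^{-0.99\ell}e^{-0.01\ell}\le Ye^{-\ell/20000}\ll YR^{-100}.
\end{equation}

Choose $\psi\ge0$ with $\psi\gg1$ on $[1/A,A]$. Let $\phi^{(1)},\phi^{(2)}$ be the sums \eqref{eq:phi} for the classes $x_0,y_0$, and put $E=E_{\phi^{(1)}}+E_{\phi^{(2)}}$. For given $v$, the number of $\x$ is
\[
\ll\frac{P^4}v\sum_{r\bmod v}|\phi^{(1)}(ar/v)|^2|\phi^{(2)}(br/v)|^2\ll\frac{P^4}v\sum_{q\mid v}qE(q).
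\]
Write $v=qk$. Both $q$ and $k$ are poor. For given $q$, the sum of $1/k$ is $O(L)$. If $q\le R$, it is $O(LR^{-100})$ by \eqref{eq:poor}.

Use Proposition~\ref{prop:level} for $q\le P^2\LL^{-1000}$. On the $O(L)$ remaining dyadic ranges, use Proposition~\ref{prop:sparse} and \eqref{eq:poor}. The total is
\[
\ll P^4(LR^{-100}+LR^{-1/4}+L^2R^{-1/2})=o(P^4).\qedhere
\]
\end{proof}

\section{Local densities}\label{sec:local}

Let $\Omega=(x_0,y_0,w_0)+M\widehat\Z^3=\prod_p\Omega_p$. The admissible integers are those in the compact set $G(\Omega)=\prod_pG(\Omega_p)$. For $\alpha\in\Q/\Z$ put
\[
s(\alpha)=\int_\Omega e(\alpha G)=s_1(\alpha)s_2(\alpha)s_3(\alpha),
\]
where the factors are the integrals over $x$, $y$ and $w$. In $|s_3|^2$, substitute $w_2=v-w_1$ and integrate over $w_1$. This gives
\begin{equation}\label{eq:s3}
|s_3(\alpha)|^2=\frac1M\int_{2w_0+M\widehat\Z}\mathbf 1_{2cMv\alpha=0}\;e\big(-\alpha cv(v-2w_0)\big)\,dv .
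\end{equation}

\begin{lemma}\label{lem:series}
The image under $G$ of Haar measure restricted to $\Omega$ has a density $\Sing\in L^2(\widehat\Z)$, with $\|\Sing\|_2^2=\sum_\alpha|s(\alpha)|^2$. Moreover, $\Sing>0$ almost everywhere on $G(\Omega)$.
\end{lemma}

\begin{proof}
For $(r,q)=1$ we have $|s_3(r/q)|^2\ll1/q$ by \eqref{eq:s3}, and $s_2(r/q)\ll q^{-1/5}$ by (K4). Letting $X\to\infty$ in Lemma~\ref{lem:binary} gives $\sum_{r\bmod q}|s_1(r/q)|^2\ll q\tau(q)^3\kappa(q)$. So
\[
\sum_\alpha|s(\alpha)|^2\ll\sum_qq^{-2/5}\tau(q)^3\kappa(q)<\infty
\]
by \eqref{eq:kappa}. Plancherel's theorem gives the first statement.

Let $\Sing_p$ be the corresponding density on $\Z_p$. The partial products of $\prod_p\Sing_p$ converge to $\Sing$ in $L^2$. The functions $\Sing_p-1$ with $p\nmid M$ are independent and have mean zero, and
\[
\sum_{p\nmid M}\|\Sing_p-1\|_2^2\le M^6\sum_\alpha|s(\alpha)|^2<\infty.
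\]
Hence $\sum_p(\Sing_p-1)^2$ converges almost everywhere, and by Kolmogorov's theorem so does $\sum_p(\Sing_p-1)$. Outside a null set, therefore, $\Sing$ vanishes only where some $\Sing_p$ does.

The map $G$ is a submersion away from the origin. So $\Sing_p$ is bounded below by a positive constant near each non-zero point of $G(\Omega_p)$. This proves the second statement.
\end{proof}

\begin{lemma}\label{lem:local}
Equation \eqref{eq:main} is soluble in every $\Z_p$ if and only if
\[
n\equiv0,1,2,7,8,9,12,13,14,15\pmod{16}.
\]
\end{lemma}

\begin{proof}
Let $p$ be odd. Modulo $p$ there are at least $(p+3)/4$ fourth powers and $(p+1)/2$ squares. By the Cauchy--Davenport theorem, every residue is represented. The zero residue is represented by $(1,0,1)$. Every non-zero solution modulo $p$ lifts by Hensel's lemma.

Modulo $16$ we have $x^4+y^4\in\{0,1,2\}$ and $w^2\in\{0,1,4,9\}$, so the condition is necessary. The classes $0,1,2,8,9,13,14$ are represented with $x$ odd. These solutions lift, since every element of $1+16\Z_2$ is a fourth power. If $n\equiv7\pmod8$, then $-n$ is a square in $\Z_2$. If $n\equiv12\pmod{16}$, then one of $-n$ and $2^4-n$ is $4$ modulo $32$, hence a square.
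\end{proof}

\begin{remark}\label{rem:positive}
For general $G$ and $p\nmid2abcM$, the same argument gives $G(\Omega_p)=\Z_p$. For the zero residue one uses a point on the smooth genus one curve $G=0$ over $\mathbb F_p$. At the other primes $G(\Omega_p)$ has non-empty interior. So the admissible integers contain an arithmetic progression.
\end{remark}

\section{The second moment}\label{sec:moment}

Fix a smooth function $\Phi\ge0$ with compact support in $(0,\infty)^3$. Assume that $y/x-|a/b|^{1/4}$ is non-zero and of constant sign on the support. Put
\[
\nu(n)=\sum_{\substack{x\in\A(x_0),\ y\in\A(y_0),\ w\equiv w_0\ (M)\\G(x,y,w)=n}}\Phi\Big(\frac xP,\frac yP,\frac w{P^2}\Big).
\]
The image of $\Phi\,dx\,dy\,dw$ under $G$ has the smooth, compactly supported density
\[
\sigma(t)=\iint_{G(x,y,w)=t}\Phi(x,y,w)\,\frac{dx\,dy}{2|c|w}.
\]

\begin{theorem}\label{thm:moment}
We have
\[
\limsup_{P\to\infty}P^{-4}\sum_n\nu(n)^2\le\|\Phi\|_2^2+\theta^4\|\Sing\|_2^2\|\sigma\|_2^2 .
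\]
\end{theorem}

\begin{proof}
The sum counts weighted solutions of \eqref{eq:F}. Consider first those with $u=0$, so that $F(\x)=0$. If the terms of $F$ cancel in pairs, then either $(x_1,y_1)=(x_2,y_2)$ or $y_1y_2/(x_1x_2)=|a/b|^{1/2}$. The assumption on $\Phi$ excludes the second case. By (K1), the solutions with $u=0$ contribute at most $(\|\Phi\|_2^2+o(1))P^4$.

For the others, define a smooth function with compact support in $(0,\infty)^5$ by
\[
\Psi(\x,v)=\Phi\Big(x_1,y_1,\frac{v-u}2\Big)\Phi\Big(x_2,y_2,\frac{v+u}2\Big),\qquad u=\frac{F(\x)}{cv}.
\]
The numbers $(v\pm u)/2$ are integers congruent to $w_0$ modulo $M$ exactly when
\begin{equation}\label{eq:conditions}
v\equiv2w_0\pmod M,\qquad F(\x)\equiv cv(v-2w_0)\pmod{2cMv}.
\end{equation}
For $V>0$, let $T_V(\x)$ be the sum of $\Psi(\x/P,v/V)$ over the positive integers $v$ satisfying \eqref{eq:conditions}. We must bound the sum of $T_{P^2}(\x)$ over the $\x\in\mathcal X$ with $F(\x)\ne0$.

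Choose $\psi_0\in C_c^\infty(0,\infty)$ equal to $1$ on the $x$- and $y$-projections of the support of $\Phi$, and put $\psi_t(x)=\psi_0(x)x^{\ii t}$. By Mellin inversion,
\begin{equation}\label{eq:mellin}
\Psi(\x,e^\xi)=\int_{\R^4}h_\bt(\xi)\,\psi_{t_1}(x_1)\psi_{t_2}(y_1)\psi_{t_3}(x_2)\psi_{t_4}(y_2)\,d\bt .
\end{equation}
The functions $h_\bt$ are supported in a fixed compact interval. Each of their $C^A$ norms decays faster than any power of $|\bt|$.

\smallskip
\emph{Step 1: reduction to rich values.} Call $\x$ \emph{good} if $F(\x)$ is tame and $m(F(\x))$ is rich. We show that the other $\x$ with $F(\x)\neq0$ contribute $o(P^4)$.

We have $T_{P^2}(\x)\ll\tau(F(\x))$, so Lemma~\ref{lem:sieve}(b) handles the values which are not tame. There are $O(P^4\LL^{-C_0-1})$ vectors with coordinates $\asymp P$ and $|F(\x)|\le P^4\LL^{-C_0-1}$. By Lemma~\ref{lem:sieve}(a) and Cauchy's inequality, they contribute $O(P^4\LL^{-1/2})$.

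In each remaining solution $F(\x)=cuv$ is tame, and both $|u|$ and $v$ lie between $P^2\LL^{-C_0-2}$ and $O(P^2)$. If neither is poor, then for every $j$
\[
\omega\big(m(F(\x));\B_j\big)\ge2\cdot0.99\ell-2\cdot\ell/100>1.95\ell,
\]
so $\x$ is good. Given $\x$, either of $|u|$ and $v$ determines the other. So the solutions in which one of them is poor contribute $o(P^4)$, by Corollary~\ref{cor:poor}.

\smallskip
\emph{Step 2: moving $v$.} Put $\lambda=1001L$ and $V=P^2e^{-\lambda}=P^2\LL^{-1001}$. Let $\x$ be good, and write $F=F(\x)$ and $m=m(F)$. Each positive $v\mid F$ is uniquely $dv'$, with $d\mid m$ and $v'\mid F/m$.

Fix $v'$. Since $(m,2cM)=1$, the conditions \eqref{eq:conditions} depend only on the class of $d$ in $(\Z/2M\Z)^\times$. Expand their indicator in characters and use \eqref{eq:mellin}. This gives
\[
|T_{P^2}(\x)-T_V(\x)|\ll\tau(F/m)\sum_{\chi\bmod2M}\int_{\R^4}g_{\chi,\bt}(m)\,d\bt,
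\]
where $g_{\chi,\bt}$ is the function of Proposition~\ref{prop:move} for $\chi$ and $h_\bt$. By that proposition and Lemma~\ref{lem:sieve}(c),
\[
\sum_{\x\text{ good}}|T_{P^2}(\x)-T_V(\x)|\ll P^4\LL^{-1/1000+\eps}.
\]
Since $T_V\ge0$, we may now restore all $\x\in\mathcal X$. It remains to prove that
\begin{equation}\label{eq:shifted}
P^{-4}\sum_{\x\in\mathcal X}T_V(\x)\longrightarrow\theta^4\|\Sing\|_2^2\|\sigma\|_2^2 .
\end{equation}

\smallskip
\emph{Step 3: the main term.} Put $S_v(\alpha)=\sum_{\x\in\mathcal X}\Psi(\x/P,v/V)e(\alpha F(\x))$. By orthogonality,
\begin{equation}\label{eq:expand}
\sum_{\x\in\mathcal X}T_V(\x)=\sum_{v\equiv2w_0\ (M)}\frac1{2|c|Mv}\sum_{\substack{\alpha\in\Q/\Z\\2cMv\alpha=0}}e\big(-\alpha cv(v-2w_0)\big)S_v(\alpha).
\end{equation}
Only $v\asymp V$ occur. So for large $P$, the denominator $q$ of $\alpha$ is at most $P^2\LL^{-1000}$. For given $q$, the sum of $1/v$ over $v\asymp V$ with $q\mid2cMv$ is $O(1/q)$.

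By \eqref{eq:mellin}, $P^{-4}S_v(\alpha)$ is an integral of products of four sums of the form \eqref{eq:phi}, evaluated at $\pm a\alpha$ and $\pm b\alpha$. Their weights have $C^2$ norm $O((1+|\bt|)^2)$, which the decay of $h_\bt$ absorbs, uniformly in $v$. Bound each product by the sum of the fourth powers of its factors. Multiplication by $a$ or $b$ on $\Q/\Z$ has fibres of size at most $|ab|$, and divides denominators by at most $|ab|$. Hence, for fixed $Q_0\ge|ab|$, Proposition~\ref{prop:level} shows that the terms of \eqref{eq:expand} with $q>Q_0$ contribute $O(P^4Q_0^{-1/4})$.

For fixed $\alpha$, Lemma~\ref{lem:marked} gives, uniformly in $v$,
\[
P^{-4}S_v(\alpha)=\theta^4|s_1(\alpha)s_2(\alpha)|^2\int\Psi(\x,v/V)\,d\x+o(1).
\]
The rest of the summand in \eqref{eq:expand} is $1/(2|c|v)$ times a periodic function of $v$. By \eqref{eq:s3}, this function has mean $|s_3(\alpha)|^2$. So the contribution of $\alpha$, divided by $P^4$, tends to
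\[
\theta^4|s(\alpha)|^2\iint\Psi(\x,v)\,\frac{d\x\,dv}{2|c|v}.
\]
For fixed $\x$ we have $w_2^2=w_1^2+F(\x)/c$, and so $dv/v=dw_1/w_2$. The double integral is therefore $\int\Phi\cdot(\sigma\circ G)=\|\sigma\|_2^2$. Letting $P\to\infty$ and then $Q_0\to\infty$, we obtain \eqref{eq:shifted} from Lemma~\ref{lem:series}.
\end{proof}

\section{The density of parameters with an integral point}\label{sec:density}

Following \cite{GS,Di}, we choose a region in which the expected number of solutions is large.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $\eta>0$, and choose a locally constant real function $\Sing'$ on $\widehat\Z$ with $\|\Sing-\Sing'\|_2\le\eta$. For fixed $\Phi$, as $P\to\infty$,
\begin{align*}
P^{-4}\sum_n\nu(n)\Sing'(n)\sigma(n/P^4)&\longrightarrow\theta^2\langle\Sing,\Sing'\rangle\|\sigma\|_2^2,\\
P^{-4}\sum_n\Sing'(n)^2\sigma(n/P^4)^2&\longrightarrow\|\Sing'\|_2^2\|\sigma\|_2^2 .
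\end{align*}
For the first limit, write the sum as one over $(x,y,w)$ and apply Lemma~\ref{lem:marked}. Together with Theorem~\ref{thm:moment}, these limits give
\begin{equation}\label{eq:variance}
\limsup_{P\to\infty}P^{-4}\sum_n\big(\nu(n)-\theta^2\Sing'(n)\sigma(n/P^4)\big)^2\le\|\Phi\|_2^2+\theta^4\eta^2\|\sigma\|_2^2 .
\end{equation}

Since $a,b,c$ are not all of the same sign, $-(a+bt^4)/c$ is positive on some compact interval $I\subset(0,\infty)$ of positive length. We may assume that $|a/b|^{1/4}\notin I$. Let $Y_0$ be a large constant, and let $Y\ge Y_0^2$. On $(0,\infty)^3$ put
\[
\Phi(x,y,w)=\Phi_1(y/x)\,\Phi_2\big(G(x,y,w)\big)\,\Phi_3(x),
\]
where the $\Phi_i$ are smooth, take values in $[0,1]$, and satisfy the following conditions:
\begin{itemize}
\item $\Phi_1$ is non-zero and supported in $I$;
\item $\Phi_2$ is supported in $[-2,2]$ and equals $1$ on $[-1,1]$;
\item $\Phi_3$ is supported in $[Y_0,2Y]$ and equals $1$ on $[2Y_0,Y]$.
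\end{itemize}
Only $\Phi_3$ depends on $Y$. On the support of $\Phi$ we have $w\asymp x^2$, so $\Phi$ satisfies the hypotheses of Section~\ref{sec:moment}. With constants independent of $Y$,
\[
\sigma(t)\asymp\Phi_2(t)\log Y,\qquad\|\Phi\|_2^2\le\int\Phi=\int\sigma\ll\log Y .
\]
Recall that $\theta$ is also independent of $Y$.

Let $\mathcal E$ be the set of admissible $n$ for which the conclusion fails, and fix $\delta>0$. Suppose that $n\in\mathcal E$ and $\delta P^4\le|n|\le P^4$, with $P$ large. Every solution counted by $\nu(n)$ satisfies the required size bound, so $\nu(n)\le K$.

If also $\Sing'(n)\ge\delta$, and $Y$ is large in terms of $\delta$ and $K$, then $n$ contributes $\gg\delta^2(\log Y)^2$ to the sum in \eqref{eq:variance}. Hence the set $\{n\in\mathcal E:\Sing'(n)\ge\delta\}$ has upper density
\[
\ll\delta+\delta^{-2}\big((\log Y)^{-1}+\eta^2\big).
\]

The other elements of $\mathcal E$ lie in $G(\Omega)\cap\{\Sing'<\delta\}$. This set is closed in $\widehat\Z$, because $\Sing'$ is locally constant. So the upper density of the integers in it is at most its measure, which is at most
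\[
\operatorname{meas}\big(G(\Omega)\cap\{\Sing<2\delta\}\big)+\eta^2\delta^{-2}.
\]
Let $Y\to\infty$, then $\eta\to0$, and then $\delta\to0$. By Lemma~\ref{lem:series}, both bounds tend to zero. Thus $\mathcal E$ has density zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Apply Theorem~\ref{thm:B} with $(a,b,c)=(1,1,-1)$ and $M=K=1$, and use Lemma~\ref{lem:local}.
\end{proof}

\begin{remark}
The exceptional set in Theorem~\ref{thm:A} is infinite: by \cite{AH}, it contains $p^2$ for every prime $p\equiv3\pmod8$. Our argument does not decide any individual $n$. In particular, it does not show that the Brauer--Manin obstruction explains every exception.
\end{remark}

\end{document}
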